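\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem*{thmu}{Theorem}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\fF}{{\mathcal F}}
\newcommand{\p}{\partial}
\newcommand{\defin}[1]{\textbf{#1}}
\numberwithin{equation}{section}

\title[The Top of the Cobordism Hierarchy]{The Top of the Cobordism Hierarchy for Contact $3$-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
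Stein cobordisms order the closed contact $3$-manifolds, with the overtwisted ones at the bottom. We prove that this order has a greatest element: there is a contact structure on the product of a circle with a genus two surface that receives a Stein cobordism from every closed contact $3$-manifold. We then construct a contact structure with the same property on every closed, oriented, irreducible $3$-manifold with nonzero Thurston norm. In particular all of these manifolds bound Stein domains, among them every closed oriented hyperbolic $3$-manifold with positive first Betti number. The underlying principle is that twisting along a closed leaf of a foliation, which produces filling obstructions when the leaf is a torus, can be undone by Legendrian surgery when the genus is at least two.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

All contact structures in this paper are positive and co-oriented. For closed contact $3$-manifolds we write
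$$
(M_-,\xi_-) \prec (M_+,\xi_+)
$$
if there is a \defin{Stein cobordism} with concave boundary $M_-$ and convex boundary $M_+$. Equivalently, $M_+$ arises from $M_-$ by attaching Weinstein handles \cite{CE}. The basic example is Legendrian surgery. The relation $\prec$ is reflexive and transitive, and Stein fillability passes from left to right.

The bottom of this order is well understood. Etnyre and Honda \cite{EH} proved that a connected overtwisted manifold lies below every connected contact manifold. Wendl \cite{W} placed overtwistedness and Giroux torsion at the start of an infinite sequence of filling obstructions, \emph{planar $k$-torsion}, and proposed to read $k$ as a degree of tightness. Latschev and Wendl \cite{LW} justified this by exhibiting a manifold of each order that admits no exact cobordism to any manifold of lower order; see Zhou \cite{Zh} for higher dimensions. On this scale all fillable manifolds look alike, yet the order continues among them. For instance, by \cite[Corollary~4]{W}, a boundary component of one of McDuff's fillings with disconnected boundary \cite{Mc} lies below no manifold containing a partially planar domain. One is led to ask whether the hierarchy ever ends:

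\begin{center}
\textit{Is there a contact $3$-manifold that lies above all others?}
\end{center}

We shall see that there is, and that such contact structures exist on a very large class of $3$-manifolds. This also answers, for that class, the older question of which $3$-manifolds bound Stein domains at all.

\subsection{Maximal contact manifolds}

\begin{defn}
A closed connected contact $3$-manifold $(M,\xi)$ is \defin{maximal} if $(M',\xi') \prec (M,\xi)$ for every closed connected contact $3$-manifold $(M',\xi')$.
\end{defn}

Taking $M'$ to be the standard sphere shows that a maximal manifold is Stein fillable. Using $1$-handles, one may also allow $M'$ to be disconnected.

\begin{thm}
\label{thm:bundle}
Suppose a closed oriented $3$-manifold $M$ fibers over the circle with connected fibers of genus at least two. Then every contact structure on $M$ that is sufficiently $C^0$-close to the tangent planes of the fibers is maximal. In particular, maximal contact $3$-manifolds exist.
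\end{thm}

An explicit example on $\Sigma_2 \times S^1$ appears in \eqref{eqn:explicit}. It follows from \cite{EH} that any \emph{finite} family of contact $3$-manifolds has an upper bound, and Lazarev \cite{La} constructed upper bounds for finite families in higher dimensions. Bowden, Crowley and Stipsicz \cite{BCS} found greatest elements for the analogous, purely topological, order on almost contact manifolds of dimension at least five. We are not aware of an earlier example of a greatest element among contact manifolds, even for exact cobordisms.

\begin{cor}
\label{cor:fillings}
Let $(M,\xi)$ be maximal.
\begin{enumerate}
\item Every compact Stein surface is, up to deformation, a subdomain of a Stein filling of $(M,\xi)$. In particular $b_2^+$ and $b_2^-$ are unbounded on these fillings.
\item Any nonempty finite collection of maximal contact manifolds is the boundary of a connected exact filling.
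\item $(M,\xi)$ embeds as a non-separating contact type hypersurface in a closed symplectic $4$-manifold.
\end{enumerate}
\end{cor}

The first contact manifolds with arbitrarily large Stein fillings were found by Baykur and Van Horn-Morris \cite{BV}. Corollary~\ref{cor:fillings} should be contrasted with the partially planar case, where (2) and (3) are impossible \cite{W} and fillings are governed by monodromy factorizations on a fixed page \cite{MRW}.

\subsection{Which $3$-manifolds bound Stein domains?}

By the work of Gabai \cite{G1} and Eliashberg--Thurston \cite{ET}, together with the existence of caps \cite{El2,Et1}, every closed oriented irreducible $3$-manifold with $b_1>0$ has a \emph{weakly} fillable contact structure. The symplectic form in that argument is positive on a closed leaf of a foliation, so it cannot be exact at the boundary, and the argument gives no strong filling. The gap is real: the contact structures on $T^3$ with Giroux torsion arise in exactly this way and are not strongly fillable \cite{El1}. Our second theorem closes the gap whenever the closed leaf can be given genus at least two.

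\begin{thm}
\label{thm:main}
Let $M$ be a closed, connected, oriented, irreducible $3$-manifold. Suppose $F \subset M$ is a closed connected oriented surface of genus at least two that minimizes the Thurston norm in its homology class. Then $M$ carries a universally tight maximal contact structure $\xi$ with $\langle c_1(\xi),[F]\rangle = \chi(F)$.
\end{thm}

\begin{cor}
\label{cor:Stein}
Every closed, connected, oriented, irreducible $3$-manifold whose Thurston norm is not identically zero is the oriented boundary of a Stein domain. This includes every closed oriented hyperbolic $3$-manifold with $b_1>0$.
\end{cor}

To our knowledge, even the existence of a strong filling is new in this generality. Legendrian surgery now produces maximal rational homology spheres as well.

\begin{cor}
\label{cor:knots}
For every knot $K \subset S^3$ of genus at least two there is an $\epsilon>0$ such that $S^3_r(K)$ carries a maximal contact structure for all rational $r \in [0,\epsilon)$. In particular there are maximal hyperbolic integer homology spheres.
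\end{cor}

\begin{remark}
Some hypothesis is needed in Corollary~\ref{cor:Stein}. Lisca \cite{Li} found an irreducible rational homology sphere with no fillable contact structure, and Kaloti and Tosun \cite{KT} found hyperbolic ones. Theorem~\ref{thm:bundle} fails in genus one, as the structures on $T^3$ mentioned above show.
\end{remark}

\subsection{Foliations and Legendrian surgery}

By a theorem of Vogel \cite{V}, a smooth foliation $\fF$ without torus leaves determines, with a few exceptions, a unique approximating contact structure $\xi(\fF)$. We combine two operations on such foliations.
\begin{itemize}
\item \emph{Deformation} does not change $\xi(\fF)$, although it can destroy one closed leaf and create another of a different genus.
\item \emph{Cutting along a closed leaf and regluing} by an arbitrary mapping class changes $\xi(\fF)$ by Legendrian surgery. This operation is reversible, since on a closed surface every mapping class is a product of positive Dehn twists.
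\end{itemize}
Together they relate any two surface bundles of genus at least two. An explicit Weinstein cobordism from an open book to a surface bundle then proves Theorem~\ref{thm:bundle}. For Theorem~\ref{thm:main} we show that the same two operations suffice to climb a sutured manifold hierarchy.

Several ideas are borrowed. Honda, Kazez and Mati\'c \cite{HKM} discovered the flexibility of contact structures near a fiber of genus at least two, and proved the pseudo-Anosov fibered case of the uniqueness theorem. The device of regluing so that a decomposing surface closes up comes from Floer theory, in the work of Ghiggini \cite{Gh2}, Ni \cite{Ni} and Kronheimer--Mrowka \cite{KM}. Baldwin and Sivek \cite{BS} combined such closures with contact surgery. Spinning a surface onto a leaf, and absorbing holonomy in a handle, are techniques from \cite{G1}.

\subsection{Open questions}

Our method needs a closed leaf. Without one, $\xi(\fF)$ need not be Stein fillable, as Ghiggini's examples show (see \cite{Gh1,Bo}). This does not exclude other contact structures on the same manifold.

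\begin{question}
Does every rational homology sphere with a co-orientable taut foliation bound a Stein domain?
\end{question}

\begin{question}
Do maximal contact manifolds exist in dimensions greater than three?
\end{question}

\section{Foliations and Stein cobordisms}
\label{sec:foliations}

\subsection{Technical background}

Foliations are smooth, co-oriented and of codimension one. A foliation of a closed connected oriented $3$-manifold will be called \defin{admissible} if it has no closed leaf of genus at most one and some leaf has positive genus. The second condition rules out foliations by planes and by cylinders, so the following applies.

\begin{thmu}[{\cite[Theorem~2.4.1]{ET}, \cite[Theorem~1.4]{V}}]
Let $\fF$ be an admissible foliation. Every $C^0$-neighborhood of $T\fF$ in the space of plane fields contains a positive contact structure. There is a neighborhood in which all positive contact structures are isotopic.
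\end{thmu}

We denote this isotopy class by $\xi(\fF)$, and call $\fF$ \defin{maximal} if $\xi(\fF)$ is maximal. The theorem shows that $\xi(\fF)$ is a locally constant function of $T\fF$, which gives:

\begin{lemma}
\label{lemma:path}
The class $\xi(\fF)$ is constant along any path of admissible foliations whose tangent planes vary continuously. \qed
\end{lemma}

An admissible foliation has no torus leaves and is therefore taut, so $\xi(\fF)$ is universally tight \cite{ET}.

\subsection{Regluing a closed leaf}

\begin{prop}
\label{prop:reglue}
Suppose an admissible foliation $\fF$ of $M$ restricts to the product foliation on $F \times [-2,2] \subset M$, where $F$ is closed and connected. Let $(M_\varphi,\fF_\varphi)$ be obtained by cutting along $F \times \{0\}$ and regluing by an orientation preserving diffeomorphism $\varphi$. Then $(M_\varphi,\xi(\fF_\varphi))$ is obtained from $(M,\xi(\fF))$ by Legendrian surgeries. Consequently $\fF_\varphi$ is maximal if and only if $\fF$ is.
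\end{prop}

\begin{proof}
The foliation $\fF_\varphi$ is admissible and depends only on the isotopy class of $\varphi$. The mapping class group of $F$ is generated by Dehn twists about non-separating curves, all of which are conjugate. The chain relation $(\tau_1 \cdots \tau_{2g})^{4g+2}=1$ expresses the inverse of one such twist as a product of positive ones. It therefore suffices to treat a single positive twist $\tau$ about a non-separating curve $a$.

Let $t$ be the coordinate on $[-2,2]$. Choose coordinates $(s,x) \in [-2,2] \times S^1$ near $a = \{s=0\}$ with $dt \wedge ds \wedge dx>0$. We may write $\tau(s,x) = (s,x+g(s))$, where $g'$ is even and supported in $[-1,1]$. Fix metrics on $M$ and $M_\tau$, and let $\epsilon>0$ be small.

\textsl{Step~1: A Legendrian curve.} We claim that there is a contact structure $O(\epsilon)$-close to $T\fF$ that equals $\ker(dt+s\,dx)$ near $L = a \times \{0\}$.

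Since $a$ is non-separating, there is a closed $1$-form $\eta$ on $F$ equal to $dx$ near $a$. Perturb $\fF$ to the foliation $\ker(dt+\epsilon f(t)\eta)$, where $f$ is supported in $(-2,2)$ and $f(t)=t$ near $0$. Let $\xi$ be a contact structure extremely close to this foliation. The characteristic foliation of $\xi$ on $a \times [-\epsilon,\epsilon]$ has a return map sending $[-\epsilon,\epsilon]$ into itself. It thus has a closed leaf, the graph of a function of $x$ with $C^1$-norm $O(\epsilon)$. After applying a diffeomorphism $O(\epsilon)$-close to the identity in $C^1$, we may assume this leaf is $L$.

Along $L$ we now have $\xi = \ker(dt+m(x)\,ds)$ with $m = O(\epsilon)$. The map $t \mapsto t+m(x)s$, cut off in a sufficiently thin tube around $L$, is again $O(\epsilon)$-close to the identity in $C^1$. So we may assume $\xi = \ker\alpha$ with $\alpha = dt$ along $L$.

Put $\alpha_0 = dt+s\,dx$, and let $\rho$ be the distance to $L$, so that $\alpha_0-\alpha = O(\rho)$. Choose a cutoff function $\chi(\rho)$, equal to $1$ near $0$, such that both its support and $\sup \rho|\chi'|$ are very small. On the support of $\chi$, the form $\alpha' = \alpha+\chi\cdot(\alpha_0-\alpha)$ satisfies
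$$
\alpha' \wedge d\alpha' = dt \wedge \big((1-\chi)\,d\alpha+\chi\,d\alpha_0\big)+O(\rho)+O(\rho|\chi'|)>0 .
$$
This proves the claim.

\textsl{Step~2: Surgery.} Suppose $\alpha' = \alpha_0$ for $|s|,|t| \le t_1$. For $0<w \ll t_1$ let $\tau_w(s,x) = (s,x+g(s/w))$. Then
$$
\tau_w^*(s\,dx) = s\,dx+dh_w, \qquad h_w(s) = w\,h(s/w),
$$
where $h' = s g'$, and $h$ is supported in $[-1,1]$ because $g'$ is even. Cut along $t=0$ and reglue by $\tau_w$. On $0 \le t \le t_1$ replace $\alpha'$ by $\alpha'+d(\nu(t)h_w)$, where $\nu=1$ near $0$ and $\nu=0$ near $t_1$. For small $w$ this is a contact form on $M_{\tau_w}$. It is the usual description of Legendrian surgery on $L$ as a Dehn twist of a page, cf.~\cite{Et2}.

\textsl{Step~3: Comparison with $\fF_\tau$.} Choose a diffeomorphism $\sigma$ of $[-2,2]$ with $\sigma(s)=ws$ on $[-1,1]$, with $\sigma(s)=s$ near $\pm 2$, and with $0<\sigma' \le 3$. Viewed as a diffeomorphism of $F$, it satisfies $\tau_w\sigma = \sigma\tau$. Apply $\sigma$ on the levels $|t| \le 1$ and interpolate linearly to the identity near $|t|=2$. This defines a diffeomorphism $\Psi : M_\tau \to M_{\tau_w}$ that preserves $t$ and whose derivative, in the coordinates $(s,x,t)$, is bounded independently of $w$. Moreover $\Psi^*d(\nu h_w) = w\,d(\nu h)$. For small $w$, the pullback of the surgered contact structure is therefore $O(\epsilon)$-close to $T\fF_\tau$.

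If $\epsilon$ is small enough, the contact structures before and after the surgery thus represent $\xi(\fF)$ and $\xi(\fF_\tau)$. The last assertion follows by applying the first to $\varphi$ and to $\varphi^{-1}$.
\end{proof}

\subsection{From open books to surface bundles}

The next construction is modeled on Serre's example of a Stein affine bundle over an elliptic curve. For Stein structures on $F \times \DD$ described by handle diagrams, see Gompf \cite{Go}.

\begin{prop}
\label{prop:openbook}
For every closed connected contact $3$-manifold $(M,\xi)$ there is a surface bundle $(M',\fF)$, with connected fibers of genus at least two, such that $(M,\xi) \prec (M',\xi(\fF))$.
\end{prop}

\begin{proof}
By \cite{Gi}, $\xi$ is supported by an open book $(P,\varphi)$. After stabilizing, we may assume $P$ has connected boundary and positive genus.

\textsl{Step~1: Data on a closed surface.} Let $z = z_1+iz_2$ be the coordinate on the torus $\CC/\ZZ^2$, and $j$ its complex structure. Fix a cutoff function $\kappa$ that vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. For small $r>0$ define closed $1$-forms by
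$$
\eta_1 = d\big(\kappa(|z|/r)\,z_2\big), \qquad \eta_2 = d\big(\kappa(|z|/r)\,z_1\big)
$$
on the disk $D = \{|z| \le 2r\}$, and by $\eta_1=dz_2$, $\eta_2=dz_1$ elsewhere. Their Euclidean norms are bounded independently of $r$.

Given $K>0$, for sufficiently small $r$ there is a Morse function $\psi$ on the torus such that
$$
\psi = K|z|^2 \text{ on } D, \qquad \psi>4Kr^2 \text{ outside } D, \qquad \Delta\psi>-1 .
$$
Indeed, take $\psi$ radial, let the flux $|z|\psi'$, which has size $O(Kr^2)$, decrease to zero over $1/8 \le |z| \le 1/4$, and perturb slightly on $|z| \ge 1/8$. Put
$$
\beta = -d\psi \circ j, \qquad \Omega = d\beta+\eta_2 \wedge \eta_1 .
$$
If $K$ is large then $\Omega$ is an area form, and $|\eta_1|^2+|\eta_2|^2 \le 1/4$ on $D$ in the metric $\Omega(\cdot,j\cdot)$. We use this metric below.

Now replace the disk $\{|z|<r\}$ by $P$, obtaining a closed surface $F$ of genus at least two. Extend $\eta_1,\eta_2$ over $P$ by zero. Extend $(\beta,\psi)$ as a Weinstein structure on $P$, with $\psi<Kr^2$ in the interior.

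\textsl{Step~2: A Weinstein structure on $F \times \RR^2$.} Let $(x,y)$ be Cartesian and $(\rho,\theta)$ polar coordinates on $\RR^2$. Set $\mu = x\eta_1+y\eta_2$ and $\nu = x\eta_2-y\eta_1$, and define
$$
\lambda = \tfrac12(x\,dy-y\,dx)+\beta+\mu, \qquad \Phi = \tfrac14\rho^2+\psi .
$$
Then $(d\lambda)^2 = 2\,dx \wedge dy \wedge \Omega>0$. The Liouville vector field is
$$
Y = X+\big(\tfrac{x}{2}+\eta_2(X)\big)\p_x+\big(\tfrac{y}{2}-\eta_1(X)\big)\p_y,
$$
where $X$ is tangent to $F$ and $\iota_X\Omega = \beta+\frac12\mu$. Over $P$ this is the product Weinstein structure. Over $F \setminus P$, the field $X$ is metrically dual to $d\psi+\frac12\mu \circ j$, so
$$
d\Phi(Y) = \tfrac14\rho^2+\big(d\psi+\tfrac12\nu\big)(X) = \tfrac14\rho^2+|X|^2+\tfrac12(\nu-\mu \circ j)(X).
$$
Outside $D$ we have $\mu \circ j = \nu$, and on $D$ we have $|\mu|,|\nu| \le \rho/2$. In both cases
$$
d\Phi(Y) \ge \tfrac18\rho^2+\tfrac12|X|^2 .
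$$
Since $|Y|$ and $|d\Phi|$ are $O(\rho+|X|)$, the field $Y$ is gradient-like for the Morse function $\Phi$. The same estimates give
$$
d(\tfrac14\rho^2)(Y) = \tfrac14\rho^2+\tfrac12\nu(X) \ge \tfrac{3}{16}\rho^2-O(\rho).
$$
Hence $F \times \DD_R$ is a Weinstein domain for all large $R$, once $\Phi$ is adjusted near its boundary. With $\epsilon = 2/R$, the contact form on the boundary is a constant multiple of
\begin{equation}
\label{eqn:explicit}
d\theta+\epsilon\,(\cos\theta\,\eta_1+\sin\theta\,\eta_2)+\tfrac12\epsilon^2\beta .
\end{equation}

\textsl{Step~3: Inserting the monodromy.} The sublevel set $\{\Phi \le Kr^2\}$ lies in the product region $P \times \RR^2$. The flow of $Y$ identifies its boundary $M_0$ with the rounded boundary of $P \times \DD_1$, which is supported by the open book $(P,\mathrm{id})$. The rest of $F \times \DD_R$ is a Weinstein cobordism from $M_0$ to $F \times \p\DD_R$.

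The backward flow of $Y$ preserves $P \times \RR^2$. It carries $P \times \p\DD_R$ onto $P' \times \p\DD_1 \subset M_0$, where $P' \subset P$ is a shrunken copy of $P$, and it multiplies $\lambda$ by a constant. The cobordism is therefore trivial over this region, so its handles may be attached in the complement of $P' \times \p\DD_1$.

At both ends, replace this copy of $(P \times S^1,\,d\theta+\frac12\epsilon^2\beta)$ by the mapping torus of $\varphi$ with the form $d\theta+\frac12\epsilon^2\beta_\theta$, where $\beta_\theta$ interpolates linearly between $\beta$ and $\varphi^*\beta$. For small $\epsilon$ this is a contact form, and it is unchanged near $\p P \times S^1$. The same handles give a Weinstein cobordism between the modified manifolds. Its concave end is supported by $(P,\varphi)$, so it is $(M,\xi)$. Its convex end is the mapping torus of $\varphi \cup \mathrm{id} : F \to F$, with a contact structure that converges to the tangent planes of the fibers as $\epsilon \to 0$.
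\end{proof}

\begin{prop}
\label{prop:bundles}
Every fibration over the circle with connected closed fibers of genus at least two is a maximal foliation.
\end{prop}

\begin{proof}
Choose $u : \Sigma_2 \to S^1$ representing a primitive cohomology class. For $m \ge 1$ the map
$$
\Sigma_2 \times S^1 \to S^1 : (z,t) \mapsto mt+u(z)
$$
is a fibration. Its fiber is a connected $m$-fold cover of $\Sigma_2$, of genus $m+1$. The foliations $\ker(m\,dt+s\,du)$, $s \in [0,1]$, are admissible because their leaves are cyclic covers of $\Sigma_2$. By Lemma~\ref{lemma:path}, all of these fibrations determine one contact structure $\xi_0$ on $\Sigma_2 \times S^1$.

Any two surface bundles of the same genus differ by regluing a fiber. Proposition~\ref{prop:reglue} thus gives
$$
(M,\xi(\fF)) \prec (\Sigma_2 \times S^1,\xi_0) \prec (M,\xi(\fF))
$$
for every bundle $(M,\fF)$ as in the statement. Now apply Proposition~\ref{prop:openbook}.
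\end{proof}

\section{Sutured manifolds and maximal foliations}
\label{sec:sutured}

\subsection{Completions}

Write $I = [0,1]$. A \defin{sutured manifold} will mean a compact oriented $3$-manifold $N$, without closed components, with a decomposition $\p N = R_- \cup \gamma \cup R_+$. Here $\gamma$ is a possibly empty union of annuli $S^1 \times I$, the \emph{sutures}, joining $\p R_-$ to $\p R_+$. We call $N$ \defin{taut} if it is irreducible and $R_\pm$ are incompressible and norm minimizing in $H_2(N,\gamma)$. We call it \defin{balanced} if $R_\pm$ have no closed components and $\chi(R_+)=\chi(R_-)$.

A \defin{decomposing surface} is a properly embedded co-oriented surface $S \subset N$ meeting $\gamma$ in vertical arcs. The decomposed manifold $N_S$ is obtained by removing $S \times (-1,1)$, adding $S \times \{-1\}$ to $R_+$ and adding $S \times \{1\}$ to $R_-$. Following \cite{J}, we call $S$ \defin{good} if it has no closed components and every component of $\p S$ meets both $R_+$ and $R_-$. We need two results of Gabai.
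\begin{itemize}
\item[(G1)] Let $N$ be taut with $\gamma=\emptyset$, and let $z \in H_2(N,\p N)$ satisfy $\p z \ne 0$. There is a decomposing surface $S$ without closed components such that $[\p S] = \p z$, the manifold $N_S$ is taut, and $S$ meets each component of $\p N$ in parallel, equally co-oriented, non-separating curves. This is \cite[Lemma~0.7]{G2}; closed components may be discarded by \cite[Lemma~0.4]{G2}.
\item[(G2)] Every taut balanced sutured manifold is reduced to a product $R \times I$ by finitely many decompositions along good surfaces, through balanced sutured manifolds. This is \cite[Theorem~4.2]{G1}, in the form given by \cite[Theorem~8.2 and Lemma~4.5]{J}.
\end{itemize}

\begin{defn}
A \defin{completion} of $N$ is a manifold
$$
C = N \cup_\gamma (T \times I),
$$
where $T$ is a compact oriented surface with $\p T \times I = \gamma$, such that the closed surfaces $F_\pm = R_\pm \cup T$ are connected and have the same genus, at least two. We call $T \times I$ its \defin{window}.
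\end{defn}

We only consider foliations of $C$ that are products near $\p C$, co-oriented inward along $F_-$ and outward along $F_+$. Such a foliation is called \defin{maximal} if gluing $F_+$ to $F_-$ turns it into an admissible maximal foliation. By Proposition~\ref{prop:reglue}, this does not depend on the gluing map.

\begin{defn}
A completion is \defin{maximal} if it carries a maximal foliation that is horizontal on the window, i.e.~tangent there to the surfaces $T \times \{t\}$. A sutured manifold is \defin{universal} if all of its completions are maximal.
\end{defn}

By Proposition~\ref{prop:bundles}, product sutured manifolds are universal.

A \defin{genus $g$ collar} of a component of $\p T$ is a connected subsurface of $T$ of genus $g$ with two boundary circles, one of which is the given component. Let $N^{(g)}$ be obtained from $N$ by attaching to each suture the product of such a surface with $I$. A completion of $N^{(g)}$ is then a completion of $N$ together with disjoint genus $g$ collars of all components of $\p T$. Attaching collars, of any genera, preserves universality.

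\subsection{Spinning a decomposing surface}

The following is the inductive step.

\begin{lemma}
\label{lemma:spin}
Let $C = N \cup (T \times I)$ be a completion in which every component of $T$ has genus at least two. Let $S \subset N$ be a possibly empty decomposing surface without closed components. Let $a \subset T$ be a properly embedded co-oriented $1$-manifold such that $\widehat{S} = S \cup (a \times I)$ is a properly embedded co-oriented surface in $C$, and put $c_\pm = \widehat{S} \cap F_\pm$. Let $T_0 \subset T$ be a union of disjoint collars of all components of $\p T$, each containing a one-holed torus disjoint from $a$. Assume one of the following:
\begin{itemize}
\item[(a)] The multicurves $c_\pm$ are nonempty and the surfaces $F_\pm \setminus c_\pm$ are connected.
\item[(b)] $T=\emptyset$, and each of $c_\pm$ consists of $k \ge 1$ parallel, equally co-oriented, non-separating curves. No union of components of $S$ has exactly $k'$ boundary circles on each of $F_\pm$ with $0<k'<k$.
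\end{itemize}
Then there is a completion $C' = N_S \cup (T' \times I)$ with these properties:
\begin{enumerate}
\item If $C'$ is maximal, then $C$ carries a maximal foliation that is horizontal on $(T \setminus T_0) \times I$.
\item In case \textup{(a)}, if $S=\emptyset$ and $a$ meets every component of $T$, then $T'$ is connected.
\item In case \textup{(b)}, every component of $T'$ has two boundary circles, and its genus can be made as large as we like.
\end{enumerate}
\end{lemma}

\begin{proof}
We shall reglue $C$ so that $\widehat{S}$ closes up, and recognize the resulting closed manifold as a glued completion of $N_S$. We then deform its foliation until $F_+$ is a leaf.

\textsl{Step~1: A circle valued function.} Put $\delta=1/10$ and rescale the window to $T \times [0,\delta]$, with height $t$. Choose a tubular neighborhood $\widehat{S} \times [-2,2]$, compatible with $F_\pm$, with $\gamma$ and with the product structure of the window. Let $r$ be its normal coordinate, increasing in the direction of the co-orientation.

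Extend $t$ to a function $C \to [0,\delta]$ that is independent of $r$ on this neighborhood and has $F_- = t^{-1}(0)$ and $F_+ = t^{-1}(\delta)$ as regular levels. Extend $\p_t$ to a vector field $V$ on $C$ with $dt(V) \ge 0$, with $dt(V)=1$ near $F_\pm$, and with $dr(V)=0$. We use $V$ to define collar coordinates near $F_\pm$.

Choose a smooth function $b : \RR \to [0,1]$ with $b=0$ on $(-\infty,-1]$, $b=1$ on $[1,\infty)$ and $b'>0$ in between, such that $b(-\frac12)=\delta$ and $b(\frac12)=1-\delta$. Define $u : C \to \RR/\ZZ$ to be $b(r)$ near $\widehat{S}$ and $0$ elsewhere, and put $u_\pm = u|_{F_\pm}$.

In case (a), both classes $[du_\pm]$ are primitive. There is thus an orientation preserving diffeomorphism $\varphi : F_+ \to F_-$ with $u_- \circ \varphi$ homotopic to $u_+$. In case (b) we can choose $\varphi$ with $u_- \circ \varphi = u_+$. For a large integer $\ell$, form the closed manifold
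$$
M' = C \cup (F_+ \times [\delta,\ell]),
$$
where $(x,\delta)$ is identified with $x \in F_+$ and $(x,\ell)$ with $\varphi(x) \in F_-$. We call the second piece the \emph{layer}.

Extend $u$ over the layer by a homotopy $u_t$ from $u_+$ to $u_- \circ \varphi$ with $|\p_t u_t|<1/2$, constant in case (b). We let this homotopy take place on a fixed interval, so that $u_t = u_+$ for $t \le 2L+3$ and $u_t = u_- \circ \varphi$ for $t \ge \ell-3$. Here $L$ is a constant depending only on $u_+$, to be fixed in Step~4. Define
$$
p = t+u : M' \to \RR/\ZZ, \qquad N_0 = N \setminus \big(S \times (-\tfrac12,\tfrac12)\big).
$$
Then $p(N_0) \subset [-\delta,2\delta]$.

Let $X = V+\chi(r)\p_r$ on $C$, where $\chi \ge 0$ equals $1$ on $[-1,1]$ and is supported in $(-2,2)$. Extend $X$ over the layer as $\p_t$, cutting off the second term in thin neighborhoods of the two ends. Then $dp(X)>0$ on the closure of $M' \setminus N_0$, and $dp(X)>1/2$ on the layer. In particular $p$ is a fibration over the complement of $[-\delta,2\delta]$. Put
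$$
C' = p^{-1}([-2\delta,3\delta]), \qquad F' = p^{-1}(\tfrac12).
$$
Thus $M'$ is obtained from $C'$ by joining its two ends with a copy of $F' \times I$.

\textsl{Step~2: The surface $F'$ is connected.} The part of $F'$ in $C$ is a graph over $\widehat{S}$, which has no closed components. Let $Z$ be the part in the layer. Let $\widetilde{F} \to F_+$ be the pullback of $\RR \to \RR/\ZZ$ by $u_+$, and lift the homotopy to $\tilde{u}_t : \widetilde{F} \to \RR$. Since $t+\tilde{u}_t$ is strictly increasing in $t$,
$$
Z \cong \{ x \in \widetilde{F} \mid \delta+\tilde{u}_\delta(x) \le \tfrac12 \le \ell+\tilde{u}_\ell(x) \}.
$$
This is the region between a lift of $c_+$ and a lift of $\varphi^{-1}(c_-)$, which move apart as $\ell \to \infty$. Each component of $\widetilde{F}$ has infinite genus, because $F_+$ has genus at least two.

In case (a), $\widetilde{F}$ is an infinite chain of copies of the connected surface $F_+ \setminus c_+$, and also a chain of copies of $F_- \setminus c_-$. For large $\ell$, every point of $Z$ can be joined within $Z$, along one chain or the other, to a fixed copy of $F_+ \setminus c_+$ in the middle. So $Z$ is connected, and hence so is $F'$.

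In case (b), $Z$ has $k$ components. Each is a chain of \emph{sheets}, meaning copies of components of $F_+ \setminus c_+$, and has one boundary circle on each of $F_\pm$. A component of $F'$ contains some number $k' \ge 1$ of these chains. It meets $C$ in a union of components of $S$ with $k'$ boundary circles on each of $F_\pm$. By hypothesis $k'=k$, so $F'$ is connected.

In both cases the genus of every component of $Z$ tends to infinity with $\ell$.

\textsl{Step~3: $C'$ is a completion of $N_S$.} The field $X$ enters $N_0$ along $R_- \cap N_0$ and $S \times \{\frac12\}$. It leaves along $R_+ \cap N_0$ and $S \times \{-\frac12\}$, and it is tangent to $\gamma$. A trajectory that has left $N_0$ can return only after crossing $S \times [-\frac12,\frac12]$ or the whole layer. Either crossing increases $p$ by more than $5\delta$, so the trajectory leaves $C'$ first.

It follows that the union $N'$ of all trajectories in $C'$ meeting $N_0$ consists of $N_0$ with flow collars attached along its entrance and exit faces. As a sutured manifold, this is $N_S$. We thicken $N'$ slightly, keeping it a union of trajectories, to make its sutures smooth. Every remaining trajectory runs from $p=-2\delta$ to $p=3\delta$. These trajectories form a window $T' \times [-2\delta,3\delta]$ whose height function is $p$. Together with Step~2, this shows that $C'$ is a completion of $N_S$. Since $dp(X)>1/2$ on the layer, $N'$ lies in a small neighborhood of
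\begin{equation}
\label{eqn:support}
N \cup (R_+ \times [\delta,2]) \cup \big(\varphi^{-1}(R_-) \times [\ell-2,\ell]\big).
\end{equation}

If $S=\emptyset$, then $T'$ is diffeomorphic to the part of $p^{-1}(\delta/2)$ outside $N$. In case (a) this surface meets the layer in a connected set, as in Step~2. It meets $T \times [0,\delta]$ in a copy of $T$ cut along $a$, with the new boundary circles lying on $F_\pm$. This proves (2).

In case (b), following $X$ backward identifies $R_-(N')$, up to isotopy in $F'$, with the union of $S$ and the last sheet of each chain in $Z$. So $T'$ consists of the $k$ chains, each shortened by one sheet. This proves (3).

\textsl{Step~4: Making $F_+$ a leaf.} Assume now that $C'$ is maximal. Then $M'$ carries a maximal foliation that equals $\ker dp$ outside $N'$. Put $t_0 = L+3$. On $F_+ \times [t_0-L,t_0+L]$ this foliation is $\ker(dt+du_+)$.

Choose a smooth function $f : \RR/\ell\ZZ \to [0,1]$ with the following properties:
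\begin{itemize}
\item $f=1$ outside $(t_0-1,t_0+1)$;
\item the zero set of $f$ is $[t_0-\frac12,t_0+\frac12]$;
\item $f = \sigma^2e^{-1/\sigma}$ at small distance $\sigma>0$ from the zero set.
\end{itemize}
Set $f_s = 1-s+sf$ for $s \in [0,1]$, and replace the foliation on $F_+ \times [t_0-1,t_0+1]$ by $\ker(dt+f_s(t)\,du_+)$.

We check that these foliations are admissible. A leaf that misses the modified region is unchanged. A leaf that meets it where $f_s=0$ is a copy of $F_+$. A leaf that meets it where $f_s>0$ is locally a level set of $\int dt/f_s+\tilde{u}_\delta$. Since $f_s \le 1$, such a leaf contains a copy of a ball of radius $(L-1)/\|du_+\|_{C^0}$ in $\widetilde{F}$. We fix $L$ so large that every such ball contains a subsurface of genus two. Then all foliations in the path are admissible, and the last one is maximal by Lemma~\ref{lemma:path}.

Cut $M'$ along the leaf $F_+ \times \{t_0\}$. The result is $C$ with collars attached along $F_\pm$. We identify it with $C$, so that the window becomes $T \times J$ with $J = [t_0-\ell,t_0]$. We have found a maximal foliation of $C$, which finishes the proof if $T=\emptyset$.

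\textsl{Step~5: Removing the holonomy from the window.} By \eqref{eqn:support}, there is a thin annular neighborhood $U$ of $\p T$ such that our foliation is $\ker(dt+f\,du)$ on $(T \setminus U) \times J$.

All remaining deformations are supported in the interior of this region, and keep the foliation transverse to $\p_t$ there. They preserve admissibility, since a closed leaf meeting the region contains a finite cover of a component of $T \setminus U$ and so has genus at least two. By Lemma~\ref{lemma:path} they preserve maximality.

On $T \times J$ write $u = u_T+v$, where $u_T = u|_{T \times \{0\}}$ and $v$ is real valued with $|\p_t v|<1/2$. Let $\chi_1 : T \to [0,1]$ vanish near $U$ and equal $1$ outside a slightly larger neighborhood. The forms
$$
dt+f(t)\,d\big(u_T+(1-s\chi_1)v\big), \qquad s \in [0,1],
$$
are integrable and positive on $\p_t$. After enlarging $U$, we may therefore assume the foliation on $(T \setminus U) \times J$ is $\ker(dt+f\eta)$. Here $\eta = du_T$ is a closed $1$-form on $T$ supported near $a$.

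Let $\tau$ be a primitive of $1/f$ on the open interval in $J$ where $f>0$. At distance $\sigma$ from an endpoint of this interval, $\tau f = \pm\sigma^2+\text{const}\cdot f$. Hence $\tau f$ extends to a smooth function $h$ with compact support in the interior of $J$, and
$$
h'f-hf' = f \quad \text{on } J .
$$
For $1$-forms $\zeta,\vartheta$ on $T$ with $d\vartheta=0$, the form $\alpha = dt+f\zeta+h\vartheta$ then satisfies
\begin{equation}
\label{eqn:affine}
\alpha \wedge d\alpha = f\,dt \wedge d_\vartheta\zeta, \qquad \text{where } d_\vartheta\zeta = d\zeta+\vartheta \wedge \zeta .
\end{equation}

Using the given one-holed tori, choose a closed form $\vartheta$ that is not exact on any component of $T_0$, and whose support lies in the interior of $T_0$ and misses both $U$ and the support of $\eta$. By \eqref{eqn:affine}, the forms $dt+f\eta+sh\vartheta$ with $s \in [0,1]$ define a path of foliations.

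Let $T_0^\circ$ be the interior of $T_0 \setminus U$. By Poincar\'e duality, the compactly supported $d_\vartheta$-cohomology of $T_0^\circ$ in degree two is dual to the space of functions $\phi$ with $d\phi = \phi\vartheta$. This space is zero, since $\vartheta$ is not exact on any component. Choose a cutoff function $\chi_2$ equal to $1$ near $U$ and supported in a slightly larger neighborhood. Then $d_\vartheta(\chi_2\eta) = d_\vartheta\kappa$ for some $1$-form $\kappa$ with compact support in $T_0^\circ$.

The form $\eta' = \chi_2\eta-\kappa$ is $d_\vartheta$-closed, equals $\eta$ near $U$ and vanishes outside $T_0$. By \eqref{eqn:affine},
$$
dt+f\big((1-s)\eta+s\eta'\big)+h\vartheta, \qquad s \in [0,1],
$$
is a path of foliations. Its endpoint is horizontal on $(T \setminus T_0) \times J$, which proves (1).
\end{proof}

\subsection{Induction on the hierarchy}

\begin{prop}
\label{prop:universal}
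For every taut balanced sutured manifold $N$ there is a $g$ such that $N^{(g)}$ is universal.
\end{prop}

\begin{proof}
We induct on the length of a sequence of decompositions as in (G2). Products are universal. So suppose $S \subset N$ is a nonempty good surface and $(N_S)^{(g)}$ is universal. Let $n$ be the number of arcs in $S \cap \gamma$.

\textsl{Step~1: Making room for the collars.} Put $N_1 = N^{(ng)}$. Extend $S$ to a good surface $S_1 \subset N_1$ by vertical strips over arcs that cross the collars. Choose these arcs so that they cut each collar into pieces of genus at least $g$.

Then $(N_1)_{S_1}$ is obtained from $N_S$ by attaching each piece, times $I$, along a component of $\gamma \setminus S$. Every suture of $N_S$ contains such a component, because $S$ is good. Hence $(N_1)_{S_1}$ is $N_S$ with a collar of genus at least $g$ attached to each suture, and it is universal.

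\textsl{Step~2: Connected windows.} Put $N_2 = N_1^{(n+2)}$. We claim that every completion of $N_2$ with connected window is maximal.

Write such a completion as $N_1 \cup (T \times I)$. Then $T$ is connected and contains a union $T_0$ of genus $n+2$ collars. The surface $S_1$ determines $n$ co-oriented points on $\p T$. Half of them are co-oriented along $\p T$ and half against it, since the arcs of $S_1 \cap R_+$ join them in opposite pairs.

Set aside a one-holed torus in each collar. In the complement of these, join the points in opposite pairs by disjoint co-oriented arcs, whose union we call $a$. We can choose the arcs one at a time so that the cut surface stays connected, as each arc lowers its genus by at most one.

Every component of $R_\pm \setminus S_1$ is adjacent to $T \setminus a$, because $R_\pm$ have no closed components and $S_1$ meets them only in arcs. So $F_\pm \setminus c_\pm$ are connected and case (a) of Lemma~\ref{lemma:spin} applies. The completion $C'$ is maximal by Step~1, and the claim follows from part (1) of the lemma.

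\textsl{Step~3: Arbitrary windows.} We show that $N_2^{(2)}$ is universal. Write a completion of it as $N_2 \cup (T \times I)$, where $T$ contains a union $T_0$ of genus two collars. In each component of $T$ choose one collar, and in it a non-separating circle that misses a one-holed torus. Let $a$ be the union of these circles.

Apply case (a) of Lemma~\ref{lemma:spin} with $S=\emptyset$. By part (2), $C'$ is a completion of $N_2$ with connected window, so it is maximal by Step~2. Part (1) finishes the proof.
\end{proof}

\section{Proofs of the main results}
\label{sec:proofs}

\subsection{Maximality}

\begin{proof}[Proof of Theorem~\ref{thm:bundle}]
A contact structure sufficiently close to the fibration $\fF$ represents $\xi(\fF)$, which is maximal by Proposition~\ref{prop:bundles}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The class $[F]$ has positive norm, so $F$ is non-separating. Cutting along it gives a connected taut sutured manifold $C$ with no sutures and boundary $F_- \sqcup F_+$. We regard $C$ as a completion of itself with empty window.

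We claim that some class in $H^1(C;\ZZ)$ restricts on $F_+$ and $F_-$ to nonzero classes of the same divisibility. The image $\Lambda$ of $H^1(C;\QQ)$ in $H^1(F_+;\QQ) \oplus H^1(F_-;\QQ)$ is Lagrangian for the difference of the two intersection forms. It suffices to find $(v_+,v_-) \in \Lambda$ with both entries integral and primitive, since a multiple of it comes from an integral class.

Suppose first that $\Lambda$ contains $(0,v_-)$ with $v_- \ne 0$. Then its projection to the second summand lies in $v_-^\perp$ and so is not injective. Hence $\Lambda$ also contains some $(v_+,0)$ with $v_+ \ne 0$. Rescale both vectors to be primitive and add them.

Otherwise $\Lambda$ is the graph of a symplectic isomorphism $A$. By the Smith normal form, in suitable integral bases $A = \operatorname{diag}(a_1,\ldots,a_{m})$, where $m \ge 4$, the $a_i$ are positive rationals and $a_{i+1}/a_i \in \ZZ$. Since $\prod a_i = 1$, both $a_1^{-1}$ and $a_m$ are integers. Then
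$$
v_+ = (a_1^{-1},0,\ldots,0,1) \quad\text{and}\quad Av_+ = (1,0,\ldots,0,a_m)
$$
are primitive. This proves the claim.

Choose such a class whose common divisibility $k \ge 1$ is least possible, and apply (G1) to its Poincar\'e dual. We obtain a surface $S$ meeting each of $F_\pm$ in $k$ parallel curves, with $C_S$ taut. By the minimality of $k$, we are in case (b) of Lemma~\ref{lemma:spin}.

The manifold $C_S$ is balanced. Indeed, both $R_\pm(C_S)$ have Euler characteristic $\chi(F)+\chi(S)$. They have no closed components, because every component of $F_\pm \setminus \p S$ borders a suture and every component of $S$ has boundary. By Proposition~\ref{prop:universal}, $(C_S)^{(g)}$ is universal for some $g$.

By part (3) of Lemma~\ref{lemma:spin}, we may assume $C'$ is a completion of $(C_S)^{(g)}$. It thus carries a maximal foliation that is horizontal on its window outside the genus $g$ collars. We place these collars at the ends of the chains that make up $T'$. Their product with the interval then meets the layer only within a distance $d$ of its ends, where $d$ is independent of $\ell$. In case (b) we have $u_t=u_+$ throughout the layer, so the induced maximal foliation of $M'$ is $\ker(dt+du_+)$ on $F_+ \times [d+1,\ell-d-1]$.

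This is all that Step~4 of the lemma uses. Taking $\ell$ large and applying that step with $t_0 = \ell/2$, we obtain a maximal foliation of $C$. The original gluing map turns it into a maximal foliation $\fF$ of $M$ that has $F$ as a leaf. The contact structure $\xi(\fF)$ is maximal and universally tight. It is homotopic to $T\fF$, so $\langle c_1(\xi(\fF)),[F]\rangle = \chi(F)$.
\end{proof}

\subsection{Fillings and surgeries}

\begin{proof}[Proof of Corollary~\ref{cor:fillings}]
For (1), attach to the given domain a Stein cobordism from its boundary to $(M,\xi)$. The numbers $b_2^\pm$ cannot decrease under inclusion, and both are unbounded on Milnor fibers.

For (2), McDuff \cite{Mc} constructed a connected exact filling with two boundary components. Joining copies of it by $1$-handles gives connected exact fillings with any positive number of boundary components. Now attach a Stein cobordism to each component.

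For (3) we use an observation of Etnyre recalled in \cite{W}. Take a connected filling of two copies of $(M,\xi)$, join the two boundary components by a $1$-handle, and cap off the result \cite{EH}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Stein}]
A norm minimizing representative of an integral class of positive norm has a component of genus at least two, and this component minimizes the norm in its own class. So Theorem~\ref{thm:main} applies, and maximal contact manifolds are Stein fillable. A closed hyperbolic $3$-manifold is irreducible and atoroidal, so its Thurston norm is positive on every nonzero class.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:knots}]
By \cite{G3}, $S^3_0(K)$ is irreducible, and a capped off minimal genus Seifert surface is norm minimizing. Theorem~\ref{thm:main} gives a maximal contact structure on it.

Realize the meridian of $K$ as a Legendrian knot in this manifold. After stabilizing, its contact framing is an integer $n<0$. For each rational $s<n$, smooth $s$-surgery on the meridian is realized by a sequence of Legendrian surgeries \cite{DG}, which preserve maximality. By a slam-dunk, the result is $S^3_{-1/s}(K)$. We may thus take $\epsilon = 1/|n|$.

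If $K$ is hyperbolic and $m$ is large, then $S^3_{1/m}(K)$ is a hyperbolic integer homology sphere.
\end{proof}

\end{document}
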